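# Breaking the square-root barrier for Property B

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $m(k)$ be the least number of edges in a $k$-uniform hypergraph that is not 2-colorable. We prove that $m(k)\ge k^{2/3-o(1)}2^k$. The best previous bound, due to Radhakrishnan and Srinivasan, was $\Omega(\sqrt{k/\log k}\,2^k)$. Equivalently, every monotone $k$-CNF formula with at most $k^{2/3-o(1)}2^k$ clauses has two complementary satisfying assignments. A randomized polynomial-time algorithm finds them.

## 1. Introduction

Goswami and Srinivasan [GS] ask when a sparse $k$-CNF formula must have satisfying assignments that are far apart. They observe that a formula on $n$ variables has two solutions at Hamming distance $n$ exactly when it is not-all-equal satisfiable. For monotone formulas this is 2-colorability of the hypergraph of clauses, known as *Property B*. Determining how many clauses can be allowed is the classical problem of estimating $m(k)$.

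The known asymptotic results are as follows.

- Erdős [E] proved $2^{k-1}\le m(k)=O(k^22^k)$.
- Erdős and Lovász [EL] suggested that the true order is $k2^k$.
- Beck [Be] proved $m(k)\ge k^{1/3-o(1)}2^k$.
- Radhakrishnan and Srinivasan [RS] proved $m(k)=\Omega(\sqrt{k/\log k}\,2^k)$. Cherkashin and Kozik [CK] later gave a short proof.

To my knowledge, the order of the last bound has not been improved since; see [GL]. We improve it by a polynomial factor.

**Theorem 1.** *Fix $\varepsilon>0$ and let $k$ be sufficiently large. Every $k$-uniform hypergraph with at most $k^{2/3-\varepsilon}2^k$ edges is 2-colorable. A randomized polynomial-time algorithm finds a proper coloring with probability $1-o(1)$ as $k\to\infty$.*

This does not reach the order suggested by Erdős and Lovász. It also does not address the conjecture of [GS] on bounded-degree formulas with arbitrary signs.

**Outline.** Color the vertices at random. We would like to repair each red edge by turning one of its vertices blue. A red vertex is *blocked* if turning it blue creates a blue edge. Markov's inequality excludes fully blocked red edges only up to about $\sqrt k\,2^k$ edges. Our main step (Section 3) shows that such edges are much rarer than Markov's inequality suggests.

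Suppose a red edge $g$ has many blocked vertices. Re-randomizing a $k^{-1/3}$ fraction of $g$ creates many blue edges that meet $g$. From this we extract independent random red and blue edges whose expected intersection is at least a constant, and each of which is hard to detect when planted in a random coloring. Section 2 shows that two such random sets must fairly often have a large intersection. A first-moment bound rules that out. Section 4 turns this into a coloring algorithm.

**Borrowed ideas.** Recoloring with random clocks comes from [Be, RS], and conditioning on the colors outside an edge from [DGK]. We also use the pinning lemma [M, RT], gradual noisy observation as in stochastic localization [El], and the planted-model viewpoint of [MNSZ]. Step 2 of Section 3 is modeled on density-restoring partitions [GPW], and Step 5 on dependent random choice [FS].

**Conventions.** Logarithms are natural, and $(X)_r=X(X-1)\cdots(X-r+1)$. We write $A-v$ for $A\setminus\{v\}$. Red is $+1$ and blue is $-1$. Families may contain repeated sets, and the *weight* of a family is
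$$w(\mathcal F)=\sum_{f\in\mathcal F}2^{-|f|}.$$

We use standard properties of relative entropy $D$, including $D(P\|Q)\ge\sum(\sqrt P-\sqrt Q)^2$. For $\pm1$ variables with means $\mu,\mu'$, Pinsker's inequality gives $D\ge(\mu-\mu')^2/2$.

We also use one case of Borell's reverse hypercontractive inequality [Bo]. Let $\mathsf T$ be the operator on functions on $\{\pm1\}^n$ that multiplies each monomial of degree $d$ by $2^{-d}$. For every $R\ge0$, under the uniform measure,
$$\mathbb E\log \mathsf TR\ \ge\ \tfrac43\log\mathbb E R^{3/4}.\tag{1}$$

## 2. Hidden random sets have large intersections

**Definition.** A random subset $a$ of a finite set $W$ is *$\Sigma$-hidden* if it can be coupled with a random $x\in\{\pm1\}^W$ so that $x=+1$ on $a$ and, for all $A$ and $X$,
$$\Pr(x=X)\le e^\Sigma2^{-|W|},\qquad \Pr(a=A,\ x=X)\le\psi(A)\,2^{|A|-|W|}.$$
Here $\psi\ge0$ is some function with $\sum_A\psi(A)\le e^\Sigma$.

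Two closure properties follow directly from the definition.

- If $T\subseteq W$, then $a\cap T$ is $\Sigma$-hidden in $T$.
- Conditioning on an event of probability at least $e^{-t}$ leaves $a$ $(\Sigma+t)$-hidden.

For independent random sets $a,b$, write $p_u=\Pr(u\in a)$ and $p_{uv}=\Pr(u,v\in a)$. Define $q_u,q_{uv}$ in the same way for $b$. Put
$$\nu_u=p_uq_u,\qquad \Lambda_\theta(a,b)=\sum_u\min(\nu_u,\theta).$$
Thus $\Lambda_\theta$ is the expected size of $a\cap b$, with each vertex's contribution capped at $\theta$.

**Theorem 2.** *For every $\lambda_0\in(0,1]$ and integer $r\ge1$ there is a constant $C$ with the following property. Suppose*
$$\Sigma\ge C,\qquad |W|\le e^\Sigma,\qquad 0<\theta\le\exp(-C\log^3\Sigma).$$
*If $a,b\subseteq W$ are independent and $\Sigma$-hidden, and $\Lambda_\theta(a,b)\ge\lambda_0$, then $\mathbb E(|a\cap b|)_r\ge\theta$.*

### 2.1 Noisy observations

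A *noisy observation* of $a$ is a vector $\xi\in\{\pm1\}^W$ whose coordinates, given $a$, are independent with means $\frac12 1_{u\in a}$. Let $\kappa(a)$ be the relative entropy of the law of $\xi$ with respect to the uniform law. We write $\kappa(a\mid\omega)$ for this quantity computed from a conditional law of $a$.

**Lemma 3.**

1. *If $a$ is $\Sigma$-hidden, then $\kappa(a)\le2\Sigma$.*
2. *$\sum_up_u^2\le8\kappa(a)$.*
3. *For any random variable $\omega$, $\ \mathbb E\,\kappa(a\mid\omega)\le\kappa(a)+I(a;\omega)$.*
4. *For fixed $A\subseteq W$, we have $\kappa(a\cap A)\le\kappa(a)$ and $\mathbb E\,\kappa(a\setminus A\mid\xi_A)\le\kappa(a)$.*

*Proof.* Part 2 follows from Pinsker's inequality and superadditivity of relative entropy with respect to a product measure. Parts 3 and 4 follow from the chain rule and data processing.

For part 1, let $R_A$ be the density of $x_{W\setminus A}$ given $a=A$, relative to the uniform law. It has mean 1 and is at most $M_A:=\psi(A)/\Pr(a=A)$. Hence $\mathbb ER_A^{3/4}\ge M_A^{-1/4}$, and (1) gives
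$$\mathbb E\log\mathsf TR_A\ge-\tfrac13\log M_A.$$

The density of $x$ is $\mathbb E_a[R_a(X)\prod_{u\in a}(1+X_u)]$, and it is at most $e^\Sigma$. Apply the averaging operator $\mathsf T$. The two factors involve disjoint coordinates, so
$$\mathbb E_a\Big[\mathsf TR_a(X)\prod_{u\in a}(1+X_u/2)\Big]\le e^\Sigma.$$
The left side equals $Z(X)\,\mathbb E[\mathsf TR_a(\xi)\mid\xi=X]$, where $Z$ is the density of $\xi$. Given $a$, the vector $\xi_{W\setminus a}$ is uniform. Jensen's inequality now yields
$$\kappa(a)=\mathbb E\log Z(\xi)\le\Sigma-\mathbb E\log\mathsf TR_a(\xi)\le\Sigma+\tfrac13\log\mathbb EM_a\le\tfrac43\Sigma.\qquad\square$$

### 2.2 An inequality for pairs

The next lemma shows that $a\cap b$ often contains a pair of vertices, provided the covariances are not too large.

**Lemma 4.** *Let $a,b\subseteq W$ be independent, let $K\ge2$, and let $J\ge1$ be an integer. Suppose that for all $u$,*
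$$p_u\ge e^{1-K},\qquad p_u,q_u\le K^{-11J},\qquad K^{-1}\le p_u/q_u\le K.$$
*Put $\lambda=\sum_u\nu_u$ and $\rho_u=\sqrt{q_u/p_u}$, and define*
$$C_a=\sum_{u,v}\rho_u\rho_v(p_{uv}-p_up_v)^2,\qquad C_b=\sum_{u,v}\frac{(q_{uv}-q_uq_v)^2}{\rho_u\rho_v},$$
$$\Pi=\sum_{u\ne v}\min\big(p_{uv}q_{uv},\,K^{15J}\nu_u\nu_v\big).$$
*Then*
$$\Big(\lambda-\frac{8(\kappa(a)+\lambda)}K\Big)_+^2\le2\Pi+\frac{3\lambda+8C_b}K+\frac{C_a+C_b}{\sqrt J}.\tag{2}$$

*Proof.* **Choosing a scale.** Let $L_{uv}=q_{uv}/(q_uq_v)$. Given $\gamma$, call a pair $u\ne v$

- *low* if $L_{uv}\le\gamma K^{-2}$,
- *high* if $L_{uv}>\gamma K^5$,
- *middle* otherwise.

The middle ranges for $\gamma=K^7,K^{14},\dots,K^{7J}$ are disjoint. Fix one of these values of $\gamma$ for which the middle pairs contribute at most $C_b/J$ to $C_b$.

**Pinning.** Write $X_u=1_{u\in a}$. For $0\le s\le\gamma$, let $Q_s$ contain each $u$ independently with probability $sq_u$. Set
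$$F(s)=\sum_vq_v\,\mathbb E_{Q_s}H(X_v\mid X_{Q_s-v}).$$
Since $H(X_v)\le p_v\log(e/p_v)\le Kp_v$, we have $0\le F(s)\le K\lambda$. Differentiating gives
$$-F'(s)=\sum_{u\ne v}q_uq_v\,\mathbb E_{Q_s}I(X_u;X_v\mid X_{Q_s-u-v}).$$
Choose $s$ for which this is at most $K\lambda/\gamma$. Put $\omega=(Q_s,X_{Q_s})$ and $I_{uv}=I(X_u;X_v\mid\omega)$. The conditional mutual information vanishes when $u$ or $v$ lies in $Q_s$. Also $I(a;\omega)\le\sum_u sq_uH(X_u)$. Therefore
$$\sum_{u\ne v}q_uq_vI_{uv}\le K\lambda/\gamma,\qquad I(a;\omega)\le\gamma K\lambda.\tag{3}$$

Let $p_u^\omega=\Pr(u\in a\mid\omega)$ and $S_{uv}=\mathbb E\,p_u^\omega p_v^\omega$. Apply $D(P\|Q)\ge\sum(\sqrt P-\sqrt Q)^2$ given $\omega$, keeping only the outcome $X_u=X_v=1$. This gives
$$S_{uv}\le2p_{uv}+2I_{uv}\qquad(u\ne v).\tag{4}$$

By the law of total covariance, $0\preceq S-pp^{\top}\preceq\operatorname{Cov}(X)$. The Frobenius norm is monotone on positive semidefinite matrices. Conjugating by $\operatorname{diag}(\sqrt{\rho_u})$, we get
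$$\sum_{u,v}\rho_u\rho_v(S_{uv}-p_up_v)^2\le C_a.\tag{5}$$

**Truncation.** Let $\tilde p_u=p_u^\omega$ if $p_u^\omega\le\gamma K^3p_u$, and let $\tilde p_u=0$ otherwise. By Lemma 3 and (3),
$$\lambda-\sum_uq_u\mathbb E\tilde p_u\le\frac K{\gamma K^3}\,\mathbb E\sum_u(p_u^\omega)^2\le\frac{8(\kappa(a)+\lambda)}K.$$
Put $\tilde S_{uv}=\mathbb E\,\tilde p_u\tilde p_v$, so that $\tilde S_{uv}\le\min(S_{uv},\gamma K^3p_up_v)$. By Jensen's inequality, the left side of (2) is at most
$$\mathbb E\Big(\sum_{u\in b}\tilde p_u\Big)^2=\sum_{u,v}q_{uv}\tilde S_{uv}.$$
We bound this sum in four parts.

*Diagonal terms* contribute at most $\gamma K^3\sum_uq_up_u^2\le\lambda/K$.

*Low pairs* contribute, by (3) and (4), at most
$$\sum_{\rm low}q_{uv}\min(2p_{uv},\gamma K^3p_up_v)+2\sum_{\rm low}q_{uv}I_{uv}\le2\Pi+2\lambda/K.$$

For the remaining pairs we have $L_{uv}>K^5$, so $q_{uv}\le2(q_{uv}-q_uq_v)$. Hence
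$$q_{uv}p_up_v=\frac{q_{uv}^2}{L_{uv}\rho_u^2\rho_v^2}\le\frac{4K}{L_{uv}}\cdot\frac{(q_{uv}-q_uq_v)^2}{\rho_u\rho_v}.\tag{6}$$

*High pairs* contribute at most $\gamma K^3\sum_{\rm high}q_{uv}p_up_v\le4C_b/K$, by (6).

*Middle pairs* contribute, by (5), (6) and Cauchy–Schwarz, at most
$$\sum_{\rm mid}q_{uv}p_up_v+\sum_{\rm mid}q_{uv}(S_{uv}-p_up_v)\le\frac{4C_b}K+\sqrt{\frac{4C_b}J\,C_a}.$$

Adding the four bounds proves (2). $\square$

### 2.3 Proof of Theorem 2

We use induction on $r$. The case $r=1$ holds because $\mathbb E|a\cap b|\ge\lambda_0$. Let $r\ge2$. Here $o(1)$ refers to $C\to\infty$ with $\lambda_0$ fixed.

**Cleaning.** By Lemma 3, both $\sum p_u^2$ and $\sum q_u^2$ are at most $16\Sigma$. Discard three kinds of vertices.

- Those with $\nu_u>\sqrt\theta$ contribute at most $16\Sigma\sqrt\theta$ to $\Lambda_\theta$.
- Those with $p_u/q_u\notin[\Sigma^{-2},\Sigma^2]$ contribute at most $32/\Sigma$.
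- Those with $\nu_u<e^{-2\Sigma}$ contribute at most $e^{-\Sigma}$.

After shrinking $W$ further if necessary, we may assume that $\lambda=\sum_u\nu_u$ lies in $[\lambda_0/2,\lambda_0]$. Every remaining vertex satisfies
$$e^{-2\Sigma}\le p_u,q_u\le\Sigma\theta^{1/4}.$$

**Partial observation.** We make the covariances small by observing part of the noise. Choose $t$ uniformly in $[0,1/2]$, and let $A=A_t$ contain each vertex independently with probability $t$. Reveal, on $A$, independent noisy observations of $a$ and $b$.

Let $a',b'$ denote $a\setminus A$ and $b\setminus A$ under the resulting conditional laws. They are independent. Primes will denote their marginals. For each fixed $A$, Lemma 3 gives
$$\mathbb E\kappa(a')\le2\Sigma,\qquad\mathbb E\sum_{u\notin A}(p'_u)^2\le16\Sigma,\tag{7}$$
and the same holds for $b'$.

Let $W'$ consist of the vertices $u\notin A$ for which both $p'_u/p_u$ and $q'_u/q_u$ lie in $[\Sigma^{-4},\Sigma^4]$. Put $\lambda'=\sum_{u\in W'}p'_uq'_u$.

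We have $\mathbb E\sum_{u\notin A}p'_uq'_u=\frac34\lambda$. Vertices with $p'_u<\Sigma^{-4}p_u$ contribute at most $\Sigma^{-4}$ to this expectation. Vertices with $p'_u>\Sigma^4p_u$ contribute at most $\Sigma^{-2}\cdot16\Sigma$, by (7). The same bounds hold for $q'$, so
$$\mathbb E\lambda'=\tfrac34\lambda-o(1).$$

Take
$$K=\Sigma^{10},\qquad J=\Big\lfloor\frac{\log(1/\theta)}{100\log K}\Big\rfloor\ge\frac{C\log^2\Sigma}{2000}.$$
Then Lemma 4 applies to $a'\cap W'$ and $b'\cap W'$. Denote its quantities by $C'_a,C'_b,\Pi'$.

**The covariances are small.** We claim that
$$\mathbb EC'_a,\ \mathbb EC'_b=O(\log\Sigma).\tag{8}$$
Write $c_{uv}=p'_{uv}-p'_up'_v$. The AM–GM inequality gives $C'_a\le\sum_{u,v\notin A}q'_vc_{uv}^2/p'_v$. Averaging over the observation of $b$ and separating the diagonal, we obtain
$$\mathbb EC'_a\le\lambda+\sum_vq_v\sum_{u\ne v}\mathbb E\big[1_{u,v\notin A}\,c_{uv}^2/p'_v\big].$$

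Let $\xi$ be the observation of $a$, and define
$$\Gamma_v(t)=\mathbb E_{A_t}D\big(\operatorname{Law}(\xi_{A_t-v}\mid v\in a)\,\big\|\,\operatorname{Law}(\xi_{A_t-v})\big).$$
Its derivative is the sum, over $u\ne v$, of the expected increase in relative entropy caused by adding $u$ to $A_t-u-v$.

When $u,v\notin A$, conditioning on $v\in a$ shifts the conditional mean of $\xi_u$ by $c_{uv}/(2p'_v)$. It also reweights the law of $\xi_A$ by $p'_v/p_v$. The chain rule and Pinsker's inequality therefore give
$$\frac{d\Gamma_v}{dt}\ge\frac1{8p_v}\sum_{u\ne v}\mathbb E\big[1_{u,v\notin A}\,c_{uv}^2/p'_v\ \big|\ t\big].$$
Integrating over $t$ yields $\mathbb EC'_a\le\lambda+16\sum_v\nu_v\Gamma_v(1/2)$.

Let $p_v^*$ be the conditional probability of $v\in a$ given the observation on $A_{1/2}-v$. Then
$$\Gamma_v(1/2)=\mathbb E[\log(p_v^*/p_v)\mid v\in a]\le\log\frac{\mathbb E(p_v^*)^2}{p_v^2}.$$
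By (7), $\sum_v\mathbb E(p_v^*)^2\le32\Sigma$. Jensen's inequality and $q_v/p_v\le\Sigma^2$ give
$$\sum_v\nu_v\Gamma_v(1/2)\le\lambda\log(32\Sigma^3/\lambda).$$
This proves (8) for $a$. The proof for $b$ is the same.

**Passing to links.** Take expectations in (2). Jensen's inequality, (7) and (8) give
$$\big(\tfrac34\lambda-o(1)\big)^2\le2\,\mathbb E\Pi'+o(1),$$
so $\mathbb E\Pi'\ge\lambda^2/4$. Since $K^{15J}\Sigma^{16}\le\theta^{-1/4}$ and the minimum is concave,
$$\frac{\lambda^2}4\le\sum_{u\ne v}\min\big(p_{uv}q_{uv},\,\theta^{-1/4}\nu_u\nu_v\big)=\sum_v\nu_v\ell_v,$$
where
$$\ell_v=\sum_{u\ne v}\min\Big(\frac{p_{uv}}{p_v}\cdot\frac{q_{uv}}{q_v},\ \theta^{-1/4}\nu_u\Big)\le\theta^{-1/4}.$$
Consequently, the vertices with $\ell_v\ge\lambda/8$ have total $\nu$-mass at least $\theta^{1/4}\lambda^2/8\ge\theta^{1/2}$.

For such a vertex $v$, let $a^v$ be $a-v$ conditioned on $v\in a$, and define $b^v$ likewise. Both are $3\Sigma$-hidden. Since $\nu_u\le\sqrt\theta$,
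$$\Lambda_{\theta^{1/4}}(a^v,b^v)\ge\ell_v\ge\lambda_0/16.$$
For large $C$ the induction hypothesis applies, and
$$\mathbb E(|a\cap b|)_r=\sum_v\nu_v\,\mathbb E(|a^v\cap b^v|)_{r-1}\ge\theta^{1/2}\theta^{1/4}\ge\theta.\qquad\square$$

## 3. Stuck edges are rare

Fix $\varepsilon>0$. Let $|V|\le k^3$, and let $\mathcal F,\mathcal G$ be families of subsets of $V$ of size at most $k$, with $w(\mathcal F),w(\mathcal G)\le k$.

For a coloring $x$, let $N_{\mathcal G}(x)$ count the red members of $\mathcal G$, and let $N_{\mathcal F}(x)$ count the blue members of $\mathcal F$. A vertex is *blocked* if it is the only red vertex of some member of $\mathcal F$. A member $g\in\mathcal G$ is *stuck* if

- $g$ is red and has at least $k/\log^2k$ blocked vertices, and
- $N_{\mathcal G}(x)\le k^2$ and $N_{\mathcal F}(x)\le k^{2/3-\varepsilon}$.

**Proposition 5.** *For $k\ge k_0(\varepsilon)$, the expected number of stuck members of $\mathcal G$ in a uniformly random coloring is at most*
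$$k^{-4/3+\varepsilon}\,w(\mathcal F)\,w(\mathcal G)+k^{-2}.$$

Markov's inequality gives the exponent $-1$ in place of $-4/3$.

The proof uses the parameters
$$h=\log^3k,\qquad\theta_1=e^{-(\log\log k)^4},\qquad j=\lceil\theta_1^{-3}\rceil,\qquad\theta_2=e^{-(\log\log k)^{13}}.$$
The quantities $h$, $1/\theta_1$, $j$ and $1/\theta_2$ are all $k^{o(1)}$.

### Step 1. Planting and pins

Choose $g\in\mathcal G$ with probability $2^{-|g|}/w(\mathcal G)$. Independently, choose a uniform coloring $y$ and a set $U$ containing each vertex independently with probability $\eta=k^{-1/3}$. Let $x$ be $y$ with $g$ recolored red. The expectation in Proposition 5 equals
$$w(\mathcal G)\Pr(g\text{ is stuck in }x).$$

Choose $j$ independent uniform vertices of $g$, called *pins*. A pin $v$ is *spoiled* if some $f\in\mathcal F$ satisfies
$$v\in f,\qquad|f\cap g|\ge2,\qquad(f\cap g)-v\subseteq U,\qquad f\setminus g\text{ is blue}.$$
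For a given pin and a given $f$ with $|f\cap g|=i\ge2$, this has probability
$$\frac i{|g|}\,2^{i-|f|}\eta^{i-1}\le\frac{8\eta\,2^{-|f|}}{|g|}.$$
A stuck member has size at least $k/\log^2k$. So outcomes with a spoiled pin contribute at most $8j(\log^2k)\,k^{-4/3}w(\mathcal F)w(\mathcal G)$ to the expectation.

Suppose the proposition fails. Then $w(\mathcal G)>k^{-2}$, and
$$\Pr(g\text{ is stuck and no pin is spoiled})>k^{-3}.$$

For each blocked $v\in g$, fix $f_v\in\mathcal F$ whose only red vertex in $x$ is $v$. Make this choice a function of $(g,x)$. Call a vertex *popular* if it lies in at least $10k(\log k)/j$ of the sets $f_v-v$.

Let $B$ be the set of blocked vertices in $g\cap U$ that are blue in $y$. Given $(g,x)$, each blocked vertex of $g$ belongs to $B$ independently with probability $\eta/2$. Put $\Delta=10k^{2/3}(\log k)/j$.

Given that $g$ is stuck, the following hold with probability $1-O(k^{-7})$, by the union bound and Chernoff's inequality.

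- **(A)** Every popular vertex lies in $f_v-v$ for some blocked pin $v$.
- **(B)** $|B|\ge k^{2/3}/(3\log^2k)$, and every unpopular vertex lies in at most $\Delta$ of the sets $f_v-v$ with $v\in B$.

Let $E_0$ be the event that $g$ is stuck, no pin is spoiled, and (A) and (B) hold. Then $\Pr(E_0)\ge0.9k^{-3}$.

### Step 2. Revealing the detectable parts of $g$

We reveal information in rounds. Initially we reveal $U$, the pins, and $x_{V\setminus U}$. Each round makes an announcement determined by $g$ and the earlier information, and then reveals more coordinates of $x$.

A *state* is the information revealed so far. In a given state, let $W\subseteq U$ be the unrevealed set, and let $\mathcal H$ be the family of members of $\mathcal G$ consistent with the state. The conditional law of $g$ is
$$\mu(g)=\frac{|g|^{-j}2^{-|g\cap W|}}{\Phi},\qquad\Phi=\sum_{g\in\mathcal H}|g|^{-j}2^{-|g\cap W|}.$$
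Given the state, $y_W$ is uniform and independent of $g$.

For $T\subseteq W$, let $Z_T$ be the conditional density of $x_T$ relative to the uniform law. The formula for $\mu$ gives
$$Z_W(x_W)\le N_{\mathcal G}(x)/\Phi,\qquad\text{hence}\qquad\Pr(N_{\mathcal G}(x)\le k^2\mid\text{state})\le k^2/\Phi.\tag{9}$$

Call $T\subseteq W$ *small* if $|T|\le k^{1/4}$. Say that $T$ *exposes* $g\in\mathcal H$ if
$$\Pr\big(Z_T(x_T)\le e^{4h}\mid g,\text{ state}\big)<e^{-4h}.$$

**One round.** As a function of the state, choose a maximal list of small sets $T_1,T_2,\dots$ with the following property: for each $l$, the family $\mathcal H_l$ of members exposed by $T_l$ but by no earlier set has $\mu$-mass at least $e^{-h}$. If $g\in\mathcal H_l$, announce $l$ and reveal $x_{T_l}$. If no listed set exposes $g$, stop.

We show that each round very likely increases $\Phi$. Write $T=T_l$, and let $Z'$ be the density of $x_T$ after the announcement. The round multiplies $\Phi$ by $\mu(\mathcal H_l)Z'(x_T)$. The set $\{Z_T>e^{4h}\}$ has uniform measure at most $e^{-4h}$. So, given the announcement,
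$$\Pr(Z'\le e^{2h})\le\Pr(Z_T\le e^{4h})+e^{2h}e^{-4h}\le2e^{-2h}.$$
Thus, with probability at least $1-2e^{-2h}$, the round multiplies $\Phi$ by at least $e^h$.

Given $U$, an initial state has probability $2^{-|V\setminus U|}\Phi/w(\mathcal G)$. There are at most $k^{3j}2^{|V\setminus U|}$ such states. Hence the initial value of $\Phi$ is at least $k^{-4j}$, except with probability $k^{2-j}$.

After $j$ increases we would have $\Phi\ge k^{-4j}e^{hj}\ge k^{10}$. By (9), the event $E_0$ would then have conditional probability at most $k^{-8}$.

It follows that, with probability at least $k^{-3}/2$, the event $E_0$ holds and the process stops after fewer than $j$ rounds with $\Phi\ge k^{-4j}$. Fix the most likely number of rounds, and call the resulting event $E$. Then $\Pr(E)\ge3k^{-4}$.

Define
$$Y=\sum_{\substack{f\in\mathcal F:\ f\text{ blue in }y\\ f\cap g\subseteq U}}k^{|f\cap g|/3}.$$
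Since $\eta=k^{-1/3}$, we have $\mathbb EY=w(\mathcal F)\le k$. By Markov's inequality and averaging, some state reached after the fixed number of rounds satisfies
$$\Pr(E\mid\text{state})\ge k^{-4},\qquad\mathbb E[Y\mid\text{state}]\le k^5,\qquad\Phi\ge k^{-4j}.\tag{10}$$

**From now on we condition on this state.** The state does not record whether the process stops there. Note that $|U\setminus W|\le jk^{1/4}$.

Let $\mathcal G^*$ consist of the members $g\in\mathcal H$ that are exposed by no set in this state's list and satisfy
$$\Pr(N_{\mathcal G}(x)\le k^2\mid g)\ge k^{-5}.$$
Then $\Pr(E\text{ and }g\in\mathcal G^*)\ge k^{-4}-k^{-5}\ge k^{-4}/2$. By maximality of the list, every small $T$ satisfies
$$\mu\{g\in\mathcal G^*:T\text{ exposes }g\}<e^{-h}.\tag{11}$$

### Step 3. A blue family that is independent of $g$

Let $z$ agree with $x$ outside $W$ and with $y$ on $W$. It is independent of $g$, and it differs from $x$ only on $g\cap W$. Every member of $\mathcal F$ that is blue in $z$ is counted in $Y$.

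Let $Q(z)$ be the union of all sets $f-v$ such that $v$ is a pin, $v\in f\in\mathcal F$, and $f-v$ is blue in $z$.

Put $t=\lceil k^{2/3}/(4\log^2k)\rceil$. Call $z$ *feasible* if there are $t$ members of $\mathcal F$, all blue in $z$, such that every vertex outside $Q(z)$ lies in at most $\Delta$ of them.

For feasible $z$, fix such a family $\mathcal F_z$ as a function of $z$ and the state. Let $\pi_z(v)$ be the fraction of its members that contain $v$. For infeasible $z$, put $\pi_z=0$.

We claim that on $E$ the coloring $z$ is feasible, and
$$\sum_{v\in g\cap W}\pi_z(v)\ge\frac12,\qquad\max_{v\in g}\pi_z(v)\le\frac{40\log^3k}j.\tag{12}$$

By (A), $Q(z)$ contains every popular vertex. By (B), $|B\cap W|\ge t$, and any $t$ of the sets $f_v$ with $v\in B\cap W$ show that $z$ is feasible.

No pin is spoiled, so $Q(z)\cap g=\emptyset$. Hence $\pi_z(v)\le\Delta/t$ for $v\in g$, which gives the second bound.

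A member of $\mathcal F_z$ that misses $g\cap W$ is blue in $x$. There are at most $k^{2/3-\varepsilon}\le t/2$ such members, which gives the first bound.

### Step 4. The hidden random sets

For a sequence $\sigma=(v_1,\dots,v_i)$ of vertices of $W$, put
$$\alpha_\sigma=\mu\{g\in\mathcal G^*:v_1,\dots,v_i\in g\},\qquad\beta_\sigma=\mathbb E\Big[1_{z\text{ feasible}}\prod_{l=1}^i\pi_z(v_l)\Big].$$
Both numbers are at most 1. When they are positive, they define two independent random subsets of $W$.

- To sample $a_\sigma$, draw $g$ from $\mu$ conditioned on the event defining $\alpha_\sigma$, and take $g\cap W$.
- To sample $b_\sigma$, reweight the law of $z$ by the integrand defining $\beta_\sigma$. Then draw $f$ uniformly from $\mathcal F_z$, and take $f\cap W$.

Their marginals are $p_\sigma(v)=\alpha_{\sigma v}/\alpha_\sigma$ and $q_\sigma(v)=\beta_{\sigma v}/\beta_\sigma$.

**Claim.** *If $\beta_\sigma\ge e^{-h/2}$, then $b_\sigma$ is $h$-hidden. If $\alpha_\sigma\ge e^{-h/2}$, then the following hold.*

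1. *$a_\sigma$ is $j^2$-hidden.*
2. *For every small $T$, the set $a_\sigma\cap T$ is within total variation distance $e^{-h/2}$ of a $9h$-hidden subset of $T$.*
3. *For $\theta\in\{\theta_1,\theta_2\}$, at most $150h/\theta^2$ vertices have $p_\sigma(v)>\theta$.*

*Proof.* Couple $b_\sigma$ with $-z_W$, whose density is at most $1/\beta_\sigma$. Take $\psi(A)=2^{-|A|}/\beta_\sigma$ if $A=f\cap W$ for some $f\in\mathcal F$ that is blue outside $W$, and $\psi(A)=0$ otherwise. By (10),
$$\sum_A\psi(A)\le\mathbb EN_{\mathcal F}(z)/\beta_\sigma\le k^5e^{h/2}\le e^h.$$

For part 1, draw $g$ as in the definition of $a_\sigma$. Then draw $x_W$ given $g$, conditioned on $N_{\mathcal G}(x)\le k^2$. This conditioning multiplies probabilities by at most $k^5$, so we can take $\psi(A)=k^5\Pr(a_\sigma=A)$. By (9) and (10), the density of $x_W$ is at most
$$e^{h/2}\cdot k^5\cdot k^{2+4j}\le e^{j^2}.$$

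For part 2, condition further on $T$ not exposing $g$. By (11), this changes the law by at most $e^{-h/2}$, and the new law is at most $2e^{h/2}\mu$. Draw $x_T$ given $g$, conditioned on $Z_T(x_T)\le e^{4h}$. This multiplies probabilities by at most $e^{4h}$, so we can take $\psi$ of total mass $e^{4h}$. The density of $x_T$ is at most $2e^{h/2}e^{4h}e^{4h}\le e^{9h}$.

Part 2 and Lemma 3 give $\sum_{v\in T}p_\sigma(v)^2\le150h$ for every small $T$. Part 3 follows because $150h/\theta^2=k^{o(1)}$. $\square$

### Step 5. The contradiction

Define *admissible* sequences recursively. The empty sequence is admissible. The sequence $\sigma v$ is admissible if $\sigma$ is admissible and either $\alpha_\sigma<e^{-h/2}$ or $p_\sigma(v)\le\theta_1$.

Let $M_i$ be the sum of $\alpha_\sigma\beta_\sigma$ over admissible sequences of length $i$. Since $g$ and $z$ are independent,
$$M_i=\mathbb E\Big[1_{g\in\mathcal G^*}\,1_{z\text{ feasible}}\sum_{\substack{\sigma\in(g\cap W)^i\\\text{admissible}}}\ \prod_{l=1}^i\pi_z(v_l)\Big].$$

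By the Claim, each admissible sequence has at most $150h/\theta_1^2$ forbidden extensions. On $E$, those lying in $g$ have total $\pi_z$-mass at most
$$\frac{150h}{\theta_1^2}\cdot\frac{40\log^3k}j\le\frac14.$$
By (12), the allowed extensions in $g\cap W$ have mass at least $1/4$. Therefore
$$M_i\ge\tfrac12k^{-4}4^{-i}\ge k^{-6}\qquad\text{for }i\le\lceil\log k\rceil.$$
Since $M_0\le1$, there is an $i<\lceil\log k\rceil$ with $M_{i+1}\ge e^{-6}M_i$. Fix this $i$.

Call an admissible sequence of length $i$ *good* if $\alpha_\sigma\beta_\sigma\ge e^{-h/2}$ and
$$\lambda_\sigma:=\sum_{v:\,p_\sigma(v)\le\theta_1}p_\sigma(v)q_\sigma(v)\ge e^{-7}.$$
Sequences with $\alpha_\sigma\beta_\sigma<e^{-h/2}$ contribute at most $k^{3(i+1)}e^{-h/2}=o(k^{-6})$ to $M_{i+1}$. Every other admissible sequence contributes $\alpha_\sigma\beta_\sigma\lambda_\sigma$, and $\lambda_\sigma\le k$. It follows that
$$\sum_{\sigma\text{ good}}\alpha_\sigma\beta_\sigma\ge k^{-8}.\tag{13}$$

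We next show that every good $\sigma$ satisfies
$$\mathbb E(|a_\sigma\cap b_\sigma|)_{100}\ge\theta_2.\tag{14}$$

*Case 1: the vertices with $p_\sigma(v)\le\theta_2$ contribute at least half of $\lambda_\sigma$.* Then $\Lambda_{\theta_2}(a_\sigma,b_\sigma)\ge e^{-8}$. Apply Theorem 2 with $\Sigma=j^2$ and $\theta=\theta_2$. This is allowed because $\log^3\Sigma=O((\log\log k)^{12})$.

*Case 2: the set $T=\{v:\theta_2<p_\sigma(v)\le\theta_1\}$ contributes at least half.* By part 3 of the Claim, $T$ is small. Replace $a_\sigma\cap T$ by the hidden set $\tilde a$ from part 2. Then $\Lambda_{\theta_1}(\tilde a,b_\sigma\cap T)\ge e^{-8}$. Apply Theorem 2 with $\Sigma=9h$ and $\theta=\theta_1$. This is allowed because $\log^3\Sigma=O((\log\log k)^3)$. Undoing the replacement changes the moment by at most $k^{100}e^{-h/2}$, so (14) holds.

By (13) and (14),
$$\sum_{\sigma\text{ good}}\alpha_\sigma\beta_\sigma\,\mathbb E(|a_\sigma\cap b_\sigma|)_{100}\ge k^{-9}.\tag{15}$$

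We now bound the same sum from above. Let $R=\max_{f\in\mathcal F_z}|f\cap g|$, with $R=0$ for infeasible $z$. Then $\sum_{v\in g}\pi_z(v)\le R$. Expanding the definitions and summing over all sequences of length $i$, we see that the left side of (15) is at most
$$\mathbb E\big[R^{\,i+100}\,1_{R\ge100}\big].$$
For $R\ge100$ and large $k$,
$$R^{\,i+100}\le k^{2\log R}\le k^{R/6}\le k^{-16}k^{R/3}\le k^{-16}Y.$$
By (10), the expectation is at most $k^{-11}$. This contradicts (15) and proves Proposition 5. $\square$

## 4. Proof of Theorem 1

Fix a small $\varepsilon>0$. It suffices to treat hypergraphs with at most $k^{2/3-4\varepsilon}2^k$ edges. "With high probability" means with probability $1-o(1)$.

### Reducing the number of vertices

Map the vertices independently and uniformly into a set of size $k^3$. A proper coloring of the image hypergraph $H$ pulls back to a proper coloring of the original one.

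Expose the vertices of an edge one at a time. Each collides with an earlier one with probability at most $k^{-2}$. So the image of the edge has expected weight at most $2^{-k}(1+k^{-2})^k$. It loses more than $k/\log k$ vertices with probability at most $2^ke^{-2k}$.

Since $4<e^2$, with high probability
$$w(H)\le L:=k^{2/3-3\varepsilon},\qquad k-k/\log k\le|f|\le k\quad\text{for all }f\in H.$$
Fix such an $H$.

### The algorithm

Put
$$\delta=\frac{2\log k}{3k},\qquad s=\Big\lceil\frac{\log k}{\sqrt{\log\log k}}\Big\rceil.$$
Choose a uniform coloring $x$ and independent uniform clocks $\tau_v\in[0,1]$. A vertex is *early* if $\tau_v\le\delta$.

Let $g$ be monochromatic in $x$. A vertex $v\in g$ is *unsafe for $g$* if there is an edge $f$ with $f\cap g=\{v\}$ such that at most $s$ vertices of $f-v$ have the color of $g$, and all of those vertices are early. Otherwise $v$ is *safe for $g$*.

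> Each monochromatic edge selects its safe vertex with the smallest clock. All selected vertices are then flipped simultaneously.

This runs in polynomial time. The algorithm fails if some monochromatic edge has no safe vertex.

We will use the estimates
$$(1+\delta)^k\le k^{2/3},\qquad s!=k^{\omega(1)},\qquad\sum_{i\le s}\frac{(2\log k)^i}{i!}\le\Big(\frac{2e\log k}s\Big)^s=k^{o(1)}.\tag{16}$$
Let $\tau\le\delta$, and consider a set whose size lies between $k-k/\log k-1$ and $k$. The binomial formula and (16) give
$$\Pr(\text{at most $s$ of its clocks are}\le\tau)\le k^{o(1)}e^{-k\tau}.\tag{17}$$

### Five likely events

With high probability, all of the following hold.

**(G1)** *At most $k^{2/3-\varepsilon}$ edges are monochromatic in $x$.* Their expected number is at most $2L$.

**(G2)** *At most $k^2$ edges have all their non-early vertices of one color.* Their expected number is at most $2L(1+\delta)^k\le2k^{4/3}$.

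**(G3)** *Every monochromatic edge has more than $s$ early vertices.* By (17), the expected number of exceptions is at most $Lk^{-2/3+o(1)}=o(1)$.

**(G4)** *There are no edges $f,g$ such that $g$ is monochromatic, $|f\cap g|\ge2$, and every vertex of $f$ with the color of $g$ is early.* If $|f\cap g|=i\ge2$, this has probability
$$2\cdot2^{-|g|}\,\delta^i\Big(\frac{1+\delta}2\Big)^{|f|-i}.$$
The sum over all pairs is at most $8L^2\delta^2k^{2/3}=o(1)$.

**(G5)** *Every monochromatic edge has at most $s$ early unsafe vertices.*

To prove (G5), it suffices by symmetry to consider red edges. Given the clocks, form the family
$$\mathcal F=\{f\setminus I:\ f\in H,\ I\subseteq f\text{ consists of early vertices},\ |I|\le s\}.$$
By (16),
$$\mathbb EN_{\mathcal F}(x)=\mathbb Ew(\mathcal F)\le L\sum_{i\le s}\frac{(2k\delta)^i}{i!}=Lk^{o(1)}.$$
So with high probability both $N_{\mathcal F}(x)$ and $w(\mathcal F)$ are at most $k^{2/3-\varepsilon}$.

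A vertex that is unsafe for a red edge is blocked with respect to $\mathcal F$. Apply Proposition 5 with $\mathcal G=H$, conditionally on the clocks, and use (G1). With high probability, every red edge has fewer than $k/\log^2k$ unsafe vertices.

The unsafe vertices of $g$ are determined by $x$ and the clocks outside $g$. If there are fewer than $k/\log^2k$ of them, then more than $s$ are early with probability at most $1/s!$. Since $L/s!=o(1)$, (G5) follows.

### No edge is monochromatic at the end

Assume (G1)–(G5). Every monochromatic edge then selects an early vertex, and that vertex is among its first $s+1$ vertices in clock order.

Suppose an edge $f$ is blue after the flips; the red case is symmetric. Let $I$ be the set of its initially red vertices. Then $I\ne\emptyset$, because every initially blue edge has a flipped vertex.

Each $u\in I$ is early and was selected by a red edge $g_u$. By (G4), $g_u\cap f=\{u\}$. Since $u$ is safe for $g_u$, we have $|I|>s$.

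We bound the probability of this configuration for a fixed $f$, conditionally on the colors outside $f$.

Let $x^f$ be $x$ with $f$ recolored blue. Let $G_f$ be the event that $x^f$ has at most $k^{2/3-\varepsilon}$ red edges and at most $k^2$ blue edges. It depends only on the colors outside $f$. It holds in our configuration by (G1) and (G2), because every vertex of $I$ is early.

For $u\in f$, let $D_u$ count the edges $g$ with $g\cap f=\{u\}$ and $g-u$ red. Let $D_f^*$ be the $\lceil k/\log k\rceil$-th largest of these numbers. Put $P=\{u\in f:D_u>D_f^*\}$, so that $|P|<k/\log k$.

*Case 1: $I\subseteq P$.* The conditional probability is at most
$$2^{-|f|}\sum_{i>s}\frac{(|P|\delta)^i}{i!}\le\frac{2^{-|f|}}{s!}.$$
The sum over $f$ is $o(1)$.

*Case 2: $I\not\subseteq P$.* Let $u$ be the vertex of $I\setminus P$ with the largest clock. By (G1), $D_u\le\min(D_f^*,k)$. Given $\tau_u=\tau\le\delta$, the following independent events must occur.

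- The vertex $u$ is red.
- Every other vertex of $f\setminus P$ is blue or has clock below $\tau$.
- Every vertex of $P$ is blue or early.
- One of the $D_u$ sets $g-u$ has at most $s$ clocks below $\tau$.

By (17), their joint probability is at most
$$2^{-|f|}(1+\tau)^k(1+\delta)^{|P|}\,D_u\,k^{o(1)}e^{-k\tau}\le2^{-|f|}k^{o(1)}D_u.$$
Sum over $u$, integrate over $\tau\le\delta$, and sum over $f$. The total probability of Case 2 is at most
$$k^{o(1)}\sum_{d=1}^k\ \sum_{f\in H}2^{-|f|}\Pr(D_f^*\ge d,\ G_f).\tag{18}$$

The inner sum is the expected number of edges $f$ that, in a uniform coloring, are blue, satisfy $G_f$, and have at least $k/\log k$ vertices each of which is the only blue vertex of at least $d$ edges.

Form $\mathcal F$ by keeping each edge of $H$ independently with probability $1/d$. With the colors exchanged, each of those vertices is blocked by $\mathcal F$ with probability at least $1-1/e$. These events are independent, because they involve disjoint sets of edges. So with probability at least $1/2$, the edge $f$ is stuck for $\mathcal F$ and $\mathcal G=H$.

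Since $\mathbb Ew(\mathcal F)\le L/d$, Proposition 5 bounds the inner sum in (18) by
$$2\big(k^{-4/3+\varepsilon}L^2/d+k^{-2}\big).$$
Hence (18) is at most
$$k^{o(1)}\big(k^{-5\varepsilon}\log k+k^{-1}\big)=o(1).$$
The final coloring is therefore proper with high probability. This proves Theorem 1. $\square$

## References

- **[Be]** J. Beck, On 3-chromatic hypergraphs, *Discrete Math.* 24 (1978).
- **[Bo]** C. Borell, Positivity improving operators and hypercontractivity, *Math. Z.* 180 (1982).
- **[CK]** D. Cherkashin and J. Kozik, A note on random greedy coloring of uniform hypergraphs, *Random Structures Algorithms* 47 (2015).
- **[DGK]** L. Duraj, G. Gutowski and J. Kozik, A note on two-colorability of nonuniform hypergraphs, arXiv:1803.03060.
- **[E]** P. Erdős, On a combinatorial problem, *Nordisk Mat. Tidskr.* 11 (1963); part II, *Acta Math. Acad. Sci. Hungar.* 15 (1964).
- **[EL]** P. Erdős and L. Lovász, Problems and results on 3-chromatic hypergraphs and some related questions, in *Infinite and Finite Sets*, North-Holland, 1975.
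- **[El]** R. Eldan, Taming correlations through entropy-efficient measure decompositions with applications to mean-field approximation, *Probab. Theory Related Fields* 176 (2020).
- **[FS]** J. Fox and B. Sudakov, Dependent random choice, *Random Structures Algorithms* 38 (2011).
- **[GL]** K. Grill and D. Linzmayer, Improved lower bounds for Property B, arXiv:2403.05674.
- **[GPW]** M. Göös, T. Pitassi and T. Watson, Query-to-communication lifting for BPP, *FOCS* 2017.
- **[GS]** M. Goswami and Adarsh Srinivasan, On diverse solutions to Max-$k$-CSP and bounded degree $k$-SAT, arXiv:2609.33156.
- **[M]** A. Montanari, Estimating random variables from random sparse observations, *European Trans. Telecommunications* 19 (2008).
- **[MNSZ]** E. Mossel, J. Niles-Weed, N. Sun and I. Zadik, A second moment proof of the spread lemma, arXiv:2209.11347.
- **[RS]** J. Radhakrishnan and Aravind Srinivasan, Improved bounds and algorithms for hypergraph 2-coloring, *Random Structures Algorithms* 16 (2000).
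- **[RT]** P. Raghavendra and N. Tan, Approximating CSPs with global cardinality constraints using SDP hierarchies, *SODA* 2012.
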